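\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\Fix}{\mathrm{Fix}}

\begin{document}
\title{Quasi-isometries of random point sets in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

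\begin{abstract}
We show that two independent Poisson processes in the hyperbolic plane are almost surely quasi-isometric, while in $\HH^d$, $d\ge3$, almost surely neither of them embeds quasi-isometrically in the other. This settles a question of Ab\'ert for all real hyperbolic spaces and their cocompact lattices.

In the plane we code the two processes by marked trees, and match the trees by means of a Pakes--Dekking type recursion. In higher dimensions we show that an embedding would induce a quasiconformal map of the boundary, and that such a map could not have a single point with an invertible derivative.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Quasi-isometries}
Coarse geometry compares metric spaces up to bounded multiplicative and additive errors. Its basic notion is the following.

\begin{defn}
A map $f:X\to Y$ between metric spaces is a \emph{quasi-isometric embedding} if there is $K\ge1$ such that for all $x,y\in X$,
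\begin{equation}\label{eq:qi}
K^{-1}d(x,y)-K\le d(f(x),f(y))\le Kd(x,y)+K .
\end{equation}
It is a \emph{quasi-isometry} if, in addition, $Y$ lies in a bounded neighborhood of $f(X)$.
\end{defn}

The real hyperbolic space $\HH^d$ has many quasi-isometries. Every quasisymmetric homeomorphism of its boundary sphere extends to one, so in every dimension $d\ge2$ they form an infinite dimensional family. Throughout the paper, a subset of a metric space carries the restricted metric.

\subsection{Random point sets}
Let $\Pi$ be a Poisson process in $\HH^d$ whose intensity is a positive multiple of the volume. The discrete analogue is a \emph{Bernoulli subset} of a finitely generated group with a word metric, in which each element is kept independently with probability $p\in(0,1)$.

Such a set has arbitrarily large holes, of all shapes, at random locations. To carry one sample to another, a quasi-isometry has to match all of these holes with one constant $K$. Ab\'ert asked when this is possible (see \cite{Abert,Peled,BS,LYZ}).

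\begin{question}[Ab\'ert]\label{q:abert}
For which groups, or homogeneous spaces, are two independent samples almost surely quasi-isometric?
\end{question}

\subsection{Main result and applications}

\subsubsection{Main theorem}
For real hyperbolic spaces the answer depends on the dimension.

\begin{thm}\label{thm:main}
Let $\Pi,\Pi'$ be independent Poisson processes in $\HH^d$, of any constant positive intensities.
\begin{enumerate}
\item If $d=2$, then a.s.\ there is a quasi-isometry $F$ of $\HH^2$ such that $F(\Pi)$ and $\Pi'$ are at finite Hausdorff distance. In particular $\Pi$ and $\Pi'$ are a.s.\ quasi-isometric.
\item If $d\ge3$, then a.s.\ there is no quasi-isometric embedding of $\Pi$ into $\Pi'$.
\end{enumerate}
\end{thm}

In part (2) the embedding and its constant may depend on both samples, and the embedding is only assumed to be defined on $\Pi$.

\subsubsection{Application to Cayley graphs}
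\begin{cor}
Let $G$ be a cocompact lattice in $\mathrm{Isom}(\HH^d)$. Two independent Bernoulli subsets of $G$ are a.s.\ quasi-isometric if $d=2$, and a.s.\ not quasi-isometric if $d\ge3$.
\end{cor}

\begin{proof}
Take a bounded Borel fundamental domain $\mathcal D$, and a Poisson process $\Pi$ which meets $\mathcal D$ with probability $p$. Then $\{g:\ g\mathcal D\cap\Pi\neq\emptyset\}$ is a Bernoulli subset of $G$. By the \v Svarc--Milnor lemma it is quasi-isometric to $\Pi$.
\end{proof}

\subsection{Known results}
On the line, Question \ref{q:abert} was studied by Peled \cite{Peled} and answered positively by Basu and Sly \cite{BS}. Basu, Sidoravicius and Sly \cite{BSS} solved a related embedding problem in $\ZZ^2$. In the other direction, Li, Yu and Zheng \cite{LYZ} recently proved that independent Bernoulli subsets of a product of two regular trees are a.s.\ not quasi-isometric. That is a higher rank space, whose quasi-isometries are rigid. To the best of our knowledge the question was open for $\HH^d$ for every $d\ge2$. Part (2) shows that the answer can be negative in rank one, in a space with an abundance of quasi-isometries.

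The scheme of our planar proof comes from Dayan's work on Diophantine approximation in random fractals \cite{Dayan}, which extends a theorem of Pakes and Dekking \cite{PD}. There a random tree is compressed until a given condition on the children of a vertex becomes very likely. A recursion in $n$ controls the probability that the condition can be met down to depth $n$, and compactness produces an infinite object. We take the same three steps for a pair of trees. The new difficulty is that a bad branch cannot be discarded, since it has to be matched too. To handle it we follow, along with the recursion, the tail of the probability that a given bad configuration matches a random one. This device is due to Basu and Sly \cite{BS}.

Passing to the boundary and zooming in at a point of differentiability, as we do for $d\ge3$, goes back to Mostow \cite{Mostow}. Schwartz \cite{Schwartz} used it for hyperbolic space with horoballs removed.

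\subsection{Structure of the paper}
In Section \ref{sec:trees} we define a matching problem for marked trees and show that a solution projects to a quasi-isometry of $\HH^2$. In Section \ref{sec:planar} we solve that problem and prove part (1) of Theorem \ref{thm:main}. Section \ref{sec:higher} contains the proof of part (2), and can be read on its own.

\section{Marked trees}\label{sec:trees}

\subsection{Preliminaries -- trees and rows}
Fix $b=240$. A \emph{marked tree} $u$ assigns a mark, \emph{occupied} or \emph{vacant}, to each finite word in the alphabet $\{0,\dots,b-1\}$. The mark of $u$ itself is that of the empty word. For a word $c$, the marks of the words beginning with $c$ form the \emph{descendant} $u^c$, which is again a marked tree. The \emph{children} of $u$ are $u^0,\dots,u^{b-1}$.

In a \emph{random tree} the marks are independent, and each is vacant with probability $\delta$. Descendants of a random tree at pairwise incomparable words are independent random trees.

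A \emph{row} $x=(x_i)$ is a finite, cyclic or bi-infinite sequence of marked trees, called its \emph{entries}. Its $i$-th \emph{link} is $(x_i,x_{i+1})$. For a pair of rows $(x,x')$ with the same index set, the $i$-th link is $(x_i,x_{i+1};x'_i,x'_{i+1})$.

To \emph{split} an entry is to replace it by its $b$ children, in order. Splitting every entry of $x$ gives the \emph{children row} of $x$. An entry of the children row is \emph{inner} if it is neither a first nor a last child. Of any three consecutive entries, at least one is inner.

\subsection{Good links}
Fix an integer $N\ge1$ and put $D=2N+1$. Let $(y,y')$ be a pair of children rows. A \emph{modification} of $(y,y')$ performs the same number of splittings, at most $D$, in each of the two rows. Each splitting is applied to an inner entry, or to an entry created by an earlier splitting. The resulting rows are paired in order. Entries to the left of all the split ones keep their partners, and so do entries to the right of them all.

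\begin{defn}\label{def:good}
Every link is \emph{$0$-good}. Suppose that $n$-good links have been defined. An \emph{$n$-repair at $i$} is a modification of $(y,y')$ which splits only within the entries of index in $(i-40,i+40)$, and after which all links between $y_{i-120}$ and $y_{i+120}$ are $n$-good.

Let $(u,v;u',v')$ be a link, and let $y,y'$ be the children rows of $(u,v)$ and $(u',v')$, indexed by $0,\dots,2b-1$. The link is \emph{$(n+1)$-good} if:
\begin{enumerate}
\item $u,u'$ have the same mark, and $v,v'$ have the same mark;
\item for each $i$ with $b/2\le i<3b/2$, either the $i$-th link of $(y,y')$ is $n$-good, or $u,v,u',v'$ are all occupied and there is an $n$-repair at $i$.
\end{enumerate}
\end{defn}

The definition is symmetric in the two rows.

\begin{lem}\label{lem:step}
Suppose that all links of a cyclic pair of rows, of length at least $b$, are $(n+1)$-good. Then one can apply to the children rows a family of $n$-repairs as in Definition \ref{def:good}(2), at positions at least $120$ apart, after which all links are $n$-good.
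\end{lem}

\begin{proof}
Condition (2) covers every link of the children rows. Among the links which are not $n$-good, choose a maximal set $I$ with pairwise distances at least $120$, and apply a repair at each $i\in I$. The stretches from $y_{i-40}$ to $y_{i+40}$ are disjoint, and the links within each stretch are now $n$-good. Any other link is unchanged. If it were not $n$-good, it would be at distance less than $120$ from some $i\in I$, contrary to the definition of a repair at $i$.
\end{proof}

The following theorem plays the role of the Pakes--Dekking theorem. It is proved in Section \ref{sec:planar}.

\begin{thm}\label{thm:links}
There is $N$ such that for all small enough $\eps>0$, with $\delta=\eps^4$, the following holds. For every $n$, a link consisting of four independent random trees is $n$-good with probability at least $1-\eps$.
\end{thm}

\subsection{Projections to $\HH^2$}\label{sec:proj}
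For $m\ge1$, the \emph{arcs of level $m$} are the $b^m$ half-open $b$-adic arcs of the circle. Let $\mathbb G$ be the graph on all arcs, in which an arc is joined to its $b$ children and to its two neighbors of the same level.

Choose $\omega>0$ so that $\Pi$ misses a set of area $\omega$ with probability $\delta$. Define $r_0=0$ and $2\pi(\cosh r_m-\cosh r_{m-1})=\omega b^m$, so that $r_m=m\log b+O(1)$. In polar coordinates, associate with an arc $I$ of level $m$ the box $I\times[r_{m-1},r_m)$. These boxes partition $\HH^2$, have area $\omega$, and have bounded diameters. Adjacent arcs have touching boxes, and two boxes at distance at most $1$ come from arcs at bounded distance in $\mathbb G$. Thus the boxes define a quasi-isometry $\mathbb G\to\HH^2$.

Call an arc occupied if its box meets $\Pi$. Each arc then carries a marked tree, and the arcs of level $1$ form a cyclic row $x$ of $b$ independent random trees. In the same way, with its own value of $\omega$ and the same $\delta$, the process $\Pi'$ gives a marked copy $\mathbb G'$ of $\mathbb G$ and a cyclic row $x'$.

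\begin{prop}\label{prop:project}
Suppose that for infinitely many $n$ all links of $(x,x')$ are $n$-good. Then there is a quasi-isometry $F$ of $\HH^2$ such that $F(\Pi)$ and $\Pi'$ are at finite Hausdorff distance.
\end{prop}

\begin{proof}
If all links are $n$-good, we may apply Lemma \ref{lem:step} $n$ times. This gives partitions $\mathcal Q_t,\mathcal Q'_t$ of the circle into arcs, and cyclic order preserving bijections $\varphi_t:\mathcal Q_t\to\mathcal Q'_t$, for $0\le t\le n$. They start with the arcs of level $1$. For $t<n$ they have the following properties, which also hold with the two sides exchanged.
\begin{enumerate}
\item[(i)] Each arc of $\mathcal Q_{t+1}$ lies between $1$ and $D+1$ levels below an arc of $\mathcal Q_t$. The first and last children of each arc of $\mathcal Q_t$ belong to $\mathcal Q_{t+1}$.
\item[(ii)] If $J\in\mathcal Q_{t+1}$ lies in $I\in\mathcal Q_t$, then $\varphi_{t+1}(J)$ lies in $\varphi_t(I)$ or in one of its two neighbors in $\mathcal Q'_t$.
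\item[(iii)] For $I\in\mathcal Q_t$, the arcs $I$ and $\varphi_t(I)$ have the same mark. They are occupied if some child of $I$ is not in $\mathcal Q_{t+1}$.
\end{enumerate}
There are finitely many choices at each step, so K\"onig's lemma gives an infinite sequence with these properties.

Let $\Gamma$ be the graph on $\bigcup_t\mathcal Q_t$ which joins neighbors in $\mathcal Q_t$, and joins each arc of $\mathcal Q_{t+1}$ to the arc of $\mathcal Q_t$ containing it. Define $\Gamma'$ likewise. By (ii), the maps $\varphi_t$ form a bi-Lipschitz bijection $\Gamma\to\Gamma'$. By (iii), it preserves marks.

We claim that the inclusion $\Gamma\to\mathbb G$ is a quasi-isometry. The levels of two neighbors in $\mathcal Q_t$ differ by at most $D$. Indeed, by (i), either they lie in one arc of $\mathcal Q_{t-1}$, or they are children of two neighbors in $\mathcal Q_{t-1}$ and inherit their difference of levels. So the inclusion is Lipschitz.

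For $I\in\mathbb G$, let $\pi(I)$ be the smallest vertex of $\Gamma$ containing $I$. It is at most $D$ levels above $I$. If $J$ is a child of $I$, then $\pi(I),\pi(J)$ are equal or adjacent in $\Gamma$. Suppose that $I,J$ are neighbors of the same level, and $\pi(I)\in\mathcal Q_t$. Let $A\in\mathcal Q_t$ contain the points of $J$ near the common endpoint. Then $A$ equals or neighbors $\pi(I)$. Moreover $A$ and $\pi(J)$ are nested, and their levels differ by at most $3D$. Hence $d_\Gamma(\pi(I),\pi(J))\le3D+1$. So $\pi$ is a Lipschitz coarse inverse of the inclusion, which proves the claim.

Finally, if $I$ is occupied then so is $\pi(I)$, either because $\pi(I)=I$ or by (iii). So the occupied vertices of $\Gamma$ are at finite Hausdorff distance from those of $\mathbb G$. The same holds for $\Gamma'$. The composition $\HH^2\to\mathbb G\to\Gamma\to\Gamma'\to\mathbb G'\to\HH^2$ is the required map.
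\end{proof}

\section{The planar case}\label{sec:planar}

\subsection{Strategy}
A link has about $b$ children links, so the recursion for Theorem \ref{thm:links} can only close if most isolated failures can be repaired. A failure is either an accident of the pairing, or is caused by a rare configuration in one of the rows. An accident is repaired by shifting one row against the other. A rare configuration is repaired by offering it $M=b^N$ possible partners, deep inside the other row. A very rare configuration needs many such steps, and we keep track of this with a negative moment.

We shall choose $\tau\le10^{-8}$, $\lambda\ge2$, $N$, $\Lambda$ and finally $\eps$, and we put $\delta=\eps^4$ and $W=\Lambda\eps$. The letter $C$ denotes absolute constants. Constants in $O(\cdot)$ may depend on $\tau,\lambda,N,\Lambda$, but not on $n$ or $\eps$, and $\eps$ is always assumed small enough. Unless fixed, the entries of a row are independent random trees. We write $\PP'$ for the probability with respect to the primed trees, the unprimed ones being fixed.

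\subsection{Blocks}
Put
\[
p_n(u,v)=\PP'\big((u,v;u',v')\text{ is not $n$-good}\big),\qquad \eps_n=\EE\,p_n(u,v).
\]
The link $(u,v)$ is \emph{$n$-easy} if $p_n(u,v)\le\tau$. For such a link, a value of $v'$ is \emph{safe} if, given this value, $(u,v;u',v')$ fails to be $n$-good with probability at most $\sqrt\tau$. Safe values of $u'$ are defined in the same way. By Markov's inequality, a random tree is safe with probability at least $1-\sqrt\tau$.

\begin{defn}
Let $w=(w_0,\dots,w_k)$, $k\ge3$, be a row whose first and last links are $n$-easy. A row $(w'_1,\dots,w'_{k-1})$ \emph{fits} $w$ if:
\begin{enumerate}
\item the links $1,\dots,k-2$ of $(w,w')$ are $n$-good;
\item $w'_1$ is safe for the first link of $w$, and $w'_{k-1}$ is safe for the last.
\end{enumerate}
We denote the probability of this event by $s_n(w)$.
\end{defn}

The following observation is the reason for condition (2).

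\begin{rem}\label{rem:fit}
Suppose that a fixed row contains pairwise disjoint rows $w$ as above, and that all links not contained in one of them are $n$-easy. The events that they are fitted are independent. Fix any values of the primed entries involved for which all these events hold. The other primed entries are still independent random trees, and every link now fails to be $n$-good with probability at most $\sqrt\tau$.
\end{rem}

We prove the following two statements by induction on $n$.
\begin{enumerate}
\item[$(A_n)$] $\eps_n\le\eps$.
\item[$(B_n)$] There is a measurable family of finite rows, called \emph{$n$-blocks}, each with $n$-easy first and last links and with $s_n>0$, which has two properties. First, a bi-infinite random row a.s.\ contains a family of pairwise disjoint $n$-blocks such that every link which is not $n$-easy is contained in one of them. Second,
\[
\sum_m W_m\le W,\quad\text{where}\quad W_m=\lambda^m\,\EE\big[s_n(x_1,\dots,x_m)^{-1/2};\ (x_1,\dots,x_m)\text{ is an $n$-block}\big].
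\]
\end{enumerate}
Both hold for $n=0$, with no blocks. From now on we assume $(A_n)$ and $(B_n)$.

A given interval of $m$ entries is an $n$-block with probability at most $\lambda^{-m}W_m$. A block is \emph{short} if it has at most $12$ entries, and \emph{long} otherwise. In a family as in $(B_n)$, a link with exactly one entry in a block is contained in no block, and so is $n$-easy.

\subsection{Moving a short block}
Let $y,y'$ be children rows, and suppose that $w=(y_a,\dots,y_{a+k})$ is a short $n$-block. Let $\Fix$ be the event that some modification, which splits only within the entries of index in $[a-4,a+15]$, makes all links between $y_{a-160}$ and $y_{a+160}$ $n$-good. Such a modification is an $n$-repair at every $i$ with $|i-a|\le20$, and it leaves the other links unchanged. Hence
\begin{equation}\label{eq:fix}
\text{on $\Fix$, every link $i\in[a-160,a+160)$ is $n$-good or has an $n$-repair.}
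\end{equation}

Let $j$ be the first inner index in $[a-4,a-2]$, and $j^*$ the first in $[a+k+2,a+k+4]$. Form a row $\tilde y$ from $y$ by $N$ splittings within $y_j$ and $N+1$ within $y_{j^*}$, each time splitting the leftmost entry obtained so far. Call $w$ \emph{clear} if $p_n\le\sqrt\eps$ for every link of $\tilde y$ between $y_{a-160}$ and $y_{a+160}$ which has no entry in $w$. This condition does not involve the entries of $w$. By $(A_n)$ and Markov's inequality, it fails with probability $O(\sqrt\eps)$.

\begin{lem}\label{lem:move}
Fix $y$ such that $w$ is clear and the links $a-1$ and $a+k$ of $y$ are $n$-easy. Let $\mathcal O$ be an event independent of $y'_j$, with $\PP'(\mathcal O)\ge1-\beta$ and $\beta\le1/4$. Then
\[
\PP'(\Fix\cap\mathcal O)\ge\big(1-\beta-O(\eps^{1/4})\big)^2\,\frac{Ms_n(w)}{2+Ms_n(w)} .
\]
\end{lem}

\begin{proof}
Consider the $M$ descendants $z=(y'_j)^c$, where
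\[
c=c_1\,(b-1-c_1)\,c_2\,(b-1-c_2)\cdots c_N\,(b-1-c_N).
\]
For each of them, split $y'_j$ and all its descendants on the way to $z$, including $z$ itself. This takes $2N+1$ splittings, so together with $\tilde y$ it is a modification.

For every $c$, exactly $N(b-1)$ of the new entries lie to the left of the children of $z$. In $\tilde y$, the entries $y_{a-1},\dots,y_{a+k+1}$ have moved $N(b-1)$ places to the right. Their partners are therefore consecutive children of $z$, starting with child number $a-1-j\in\{1,2,3\}$.

Let $S_z$ be the event that all links between $y_{a-1}$ and $y_{a+k+1}$ are $n$-good in this modification, and that, given the partners of $y_{a-1}$ and $y_{a+k+1}$, each of the two adjoining links fails with probability at most $\eps^{1/4}$. The events $S_z$ depend on disjoint subtrees of $y'_j$. So they are independent, and they have a common probability $q$. Conditioning on $w$ being fitted, and using Remark \ref{rem:fit}, clearness and Markov's inequality, we get
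\[
q\ge s_n(w)\big(1-4\sqrt\tau-2\eps^{1/4}\big)\ge s_n(w)/2 .
\]
Given $S_z$, each of the $O(1)$ other links between $y_{a-160}$ and $y_{a+160}$ fails with probability at most $\eps^{1/4}$, and $\mathcal O$ fails with probability at most $\beta$.

Let $Z$ be the number of $z$ for which $S_z$ and $\mathcal O$ hold and none of these links fails. Then $Z>0$ implies $\Fix\cap\mathcal O$, and
\[
\EE'Z\ge\big(1-\beta-O(\eps^{1/4})\big)Mq,\qquad
\EE'Z^2\le\EE'\Big(\sum_z\mathbf 1_{S_z}\Big)^2\le Mq+(Mq)^2 .
\]
The lemma follows from $\PP'(Z>0)\ge(\EE'Z)^2/\EE'Z^2$.
\end{proof}

\subsection{The probability of a bad link}
Put $\eta=\lambda^{-12}+M^{-1/2}$.

\begin{lem}\label{lem:annealed}
$\eps_{n+1}\le C(\tau\eps+\eta W)+O(\eps^{5/4})$.
\end{lem}

\begin{proof}
We may regard the link as part of a bi-infinite pair of random rows, with children rows $y,y'$. Let $E_i$ be the event that link $i$ of $(y,y')$ is not $n$-good and has no $n$-repair. Then $\eps_{n+1}\le4\delta+b\max_i\PP(E_i)$. We split $E_i$ into three cases.

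\emph{Case 1: one of the links $i-1,i,i+1$ of $y$ is not $n$-easy.} By $(B_n)$, that link is a.s.\ contained in a block $w$ whose two adjoining links are $n$-easy. The probability that a long block contains one of the three links is at most
\[
\sum_{m>12}(m+1)\lambda^{-m}W_m\le C\lambda^{-12}W .
\]
There are at most $C$ intervals that a short block could occupy. For each of them, the probability that it is a block which is not clear is $O(W\sqrt\eps)$, by independence. If $w$ is short and clear, then $E_i$ implies that $\Fix$ fails, by \eqref{eq:fix}. By Lemma \ref{lem:move} with $\beta=0$, this has $\PP'$-probability at most $O(\eps^{1/4})+(2/(Ms_n(w)))^{1/2}$. Taking expectations, Case 1 contributes at most $C\eta W+O(\eps^{5/4})$.

\emph{Case 2: one of the links $i-1,i,i+1$ of $y'$ is not $n$-easy.} By symmetry the same bound holds.

\emph{Case 3: all six links are $n$-easy.} Split one inner entry of $y$ with index in $[i-4,i-2]$, and one inner entry of $y'$ with index in $[i+3,i+5]$, chosen independently of the trees. This moves $y_{i-1},\dots,y_{i+2}$ by $b-1$ places and does not move $y'_{i-1},\dots,y'_{i+2}$. On $E_i$ this modification is not a repair. So the original link $i$, and one of at most $C$ links of the modified pair, both fail to be $n$-good.

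Three links of the modified pair contain $y_i$ or $y_{i+1}$. Their unprimed parts are the links $i-1,i,i+1$ of $y$, and their primed parts are independent of $y,y'_i,y'_{i+1}$. Each therefore contributes at most $\tau\eps_n$. The same is true of the three links containing $y'_i$ or $y'_{i+1}$. Every other link is independent of the original link $i$, and contributes at most $\eps_n^2$.
\end{proof}

\subsection{Blocks of the next level}
We now assume $(A_{n+1})$ as well, so that a link fails to be $(n+1)$-easy with probability at most $\eps/\tau$.

Consider a row $x$, together with a family $\mathscr F$ of pairwise disjoint $n$-blocks in its children row, such that all children links not contained in one of them are $n$-easy. The \emph{defects} of $x$ are
\begin{itemize}
\item its vacant entries;
\item its links which are not $(n+1)$-easy;
\item the members of $\mathscr F$.
\end{itemize}
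A defect \emph{occupies} the entries of $x$ which belong to it, or which have a child in it.

\begin{defn}
A row $w=(x_0,\dots,x_k)$ is an \emph{$(n+1)$-block} if it has a link which is not $(n+1)$-easy, and there is a family $\mathscr F$ as above such that the defects occupy only entries among $x_3,\dots,x_{k-3}$, and every entry is within distance $3$ of an entry occupied by a defect.
\end{defn}

In particular, the first and last links of $w$ are $(n+1)$-easy. We first bound $s_{n+1}(w)$ from below in two ways.

\begin{lem}\label{lem:copy}
Let $w$ be an $(n+1)$-block with $L$ entries, $h$ of which are vacant.
\begin{enumerate}
\item $s_{n+1}(w)\ge2^{-L}\delta^h\prod_{v\in\mathscr F}s_n(v)$.
\item If $h=0$, $L\le10$, and $\mathscr F$ consists of one short clear block $v$, then $s_{n+1}(w)\ge\min\{1,Ms_n(v)\}/12$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) With probability $\delta^h\prod s_n(v)$, every member of $\mathscr F$ is fitted, and $x'_i$ is vacant whenever $x_i$ is. Fix the variables involved so that this holds. The remaining variables are still independent, and none of the fixed ones belongs to $x'_1$ or $x'_{k-1}$.

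For $1\le i\le k-1$, let $\mathcal D_i$ be the event that one of the following occurs:
\begin{itemize}
\item $x_i$ and $x'_i$ have different marks;
\item a children link which starts in $x_i$ and ends within $x_1,\dots,x_{k-1}$ is not $n$-good;
\item $i\in\{1,k-1\}$ and $x'_i$ is not safe for the first, respectively last, link of $w$.
\end{itemize}
If no $\mathcal D_i$ occurs, then $w$ is fitted. By Remark \ref{rem:fit}, $\mathcal D_i$ has conditional probability at most $\delta+(b+1)\sqrt\tau\le1/8$. It depends only on $x'_i$ and $x'_{i+1}$. The Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}, with all weights $1/2$, shows that no $\mathcal D_i$ occurs with probability at least $2^{-L}$.

(2) Let $v$ start at $y_a$. The entries $y_{a-160},\dots,y_{a+160}$ are children of $x_2,\dots,x_{k-2}$. Let $\mathcal O$ be the event that $x'_1,\dots,x'_{k-1}$ are occupied, $x'_1$ and $x'_{k-1}$ are safe, and all children links within $x_1,\dots,x_{k-1}$ with index outside $[a-160,a+160)$ are $n$-good. It is independent of $y'_j$, and it fails with probability at most $10\delta+2\sqrt\tau+10b\tau\le1/4$. By \eqref{eq:fix}, $w$ is fitted on $\Fix\cap\mathcal O$. Now apply Lemma \ref{lem:move}.
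\end{proof}

To sum over blocks we need independent defects. \emph{Select} all vacant entries and all members of $\mathscr F$. Then select a maximal family of pairwise disjoint links which are not $(n+1)$-easy and which avoid the entries occupied by the defects selected so far. The selected defects depend on disjoint sets of marks. Every unselected defect shares an entry with a selected one.

Let the \emph{size} of a defect be $10$ for an entry or a link, and $10+m/b$ for an $n$-block with $m$ entries. This bounds the number of entries within distance $4$ of the defect. So a block with $L$ entries satisfies
\begin{equation}\label{eq:size}
L\le\sum_{\Delta\text{ selected}}\size(\Delta).
\end{equation}

\begin{lem}\label{lem:cover}
A bi-infinite random row a.s.\ contains pairwise disjoint $(n+1)$-blocks which contain all its links that are not $(n+1)$-easy.
\end{lem}

\begin{proof}
Take $\mathscr F$ from $(B_n)$. Enlarge the interval occupied by each defect by $3$ entries on both sides, and merge intervals which share an entry. Each finite merged interval containing a link which is not $(n+1)$-easy is an $(n+1)$-block. It remains to exclude infinite merged intervals.

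Select defects in the whole row. Suppose that a given interval of $L$ entries lies in one merged interval. Then the selected defects within distance $4$ of it have total size at least $L$. By independence and a union bound, the probability of this is at most
\[
4^{-L}\exp\Big(\sum_\Delta4^{\size(\Delta)}\,\PP(\Delta)\Big).
\]
Here $\Delta$ ranges over the possible locations of defects within distance $4$ of the interval, and $\PP(\Delta)$ is the probability that the location is a vacant entry, a link which is not $(n+1)$-easy, or an $n$-block, according to its type. The sum is at most
\[
CL(\delta+\eps/\tau)+C\sum_m(L+m)\,4^{m/b}\lambda^{-m}W_m=O(\eps)L .
\]
So the probability tends to $0$ as $L\to\infty$.
\end{proof}

\begin{lem}\label{lem:weight}
The sum in $(B_{n+1})$ is at most $C\lambda^{10}(\eps/\tau+\eta W)+O(\eps^{5/4})$.
\end{lem}

\begin{proof}
For a defect $\Delta$, let $g(\Delta)$ be $\delta^{-1/2}$ if it is a vacant entry, $1$ if it is a link, and $s_n(\Delta)^{-1/2}$ if it is an $n$-block. By Lemma \ref{lem:copy}(1) and \eqref{eq:size}, a block $w$ with $L$ entries satisfies
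\begin{equation}\label{eq:product}
\lambda^Ls_{n+1}(w)^{-1/2}\le4^{-L}\prod_{\Delta\text{ selected}}(8\lambda)^{\size(\Delta)}g(\Delta).
\end{equation}
We sum over $L$ and over the possible locations of the selected defects. For each set of locations, the expectation of the product factorizes. Since $(8\lambda)^{1/b}\le\lambda$, the expected factors of all locations starting in one given entry add up to at most
\[
\sigma=(8\lambda)^{10}\big(\delta^{1/2}+\eps/\tau+bW\big)=O(\eps).
\]
Hence blocks with at least two selected defects contribute at most
\[
\sum_L4^{-L}(L\sigma)^2e^{L\sigma}=O(\eps^2).
\]

Suppose now that there is just one selected defect. By \eqref{eq:product}, vacant entries and links contribute at most $C\lambda^{10}(\delta^{1/2}+\eps/\tau)$. Long $n$-blocks contribute at most
\[
C\lambda^{10}\sum_{m>12}(8\lambda)^{m/b}\lambda^{-m}W_m\le C\lambda^{10}\lambda^{-12}W .
\]

In the remaining case the defect is a short $n$-block $v$. Then $L\le10$ by \eqref{eq:size}, and there are at most $C$ choices for $L$ and for the location of $v$. Those $v$ which are not clear contribute $O(W\sqrt\eps)$, by \eqref{eq:product} and independence. If $v$ is clear, then Lemma \ref{lem:copy}(2) gives
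\[
\lambda^Ls_{n+1}(w)^{-1/2}\le4\lambda^{10}\big(1+M^{-1/2}s_n(v)^{-1/2}\big).
\]
The second term contributes at most $C\lambda^{10}M^{-1/2}W$. The first contributes at most $C\lambda^{10}\eps/\tau$, because $w$ has a link which is not $(n+1)$-easy.
\end{proof}

\subsection{Final step}
\begin{proof}[Proof of Theorem \ref{thm:links}]
Let $C\ge1$ be an absolute constant which serves in both Lemmas \ref{lem:annealed} and \ref{lem:weight}. Choose in turn $\tau\le10^{-8}$, $\lambda\ge2$, $N$ and $\Lambda$ such that
\[
C\tau\le\tfrac14,\qquad \frac{8C^2}{\lambda^2\tau}\le\tfrac14,\qquad b^N\ge\lambda^{24},\qquad \Lambda=\frac{4C\lambda^{10}}{\tau}.
\]
Then $\eta\le2\lambda^{-12}$, so $C\eta\Lambda\le1/4$ and $C\lambda^{10}\eta\le1/4$.

Assume $(A_n)$ and $(B_n)$. Lemma \ref{lem:annealed} gives $\eps_{n+1}\le\eps/2+O(\eps^{5/4})$, which implies $(A_{n+1})$. Lemma \ref{lem:weight} then bounds the sum in $(B_{n+1})$ by $W/2+O(\eps^{5/4})$. Together with Lemmas \ref{lem:copy}(1) and \ref{lem:cover}, this implies $(B_{n+1})$. How small $\eps$ has to be does not depend on $n$, so $(A_n)$ holds for all $n$.
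\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Fix a small $\eps$, and code $\Pi,\Pi'$ as in subsection \ref{sec:proj} with $\delta=\eps^4$. For each $n$, all $b$ links of $(x,x')$ are $n$-good with probability at least $1-b\eps$. Hence, with probability at least $1-b\eps$, this happens for infinitely many $n$, and Proposition \ref{prop:project} applies. Its conclusion does not depend on the coding, so we may let $\eps\to0$.
\end{proof}

\section{The higher dimensional case}\label{sec:higher}

Put $\nu=d-1$, and use the upper half-space model $\HH^d=\RR^\nu\times(0,\infty)$. Until the final step we allow any $d\ge2$. It is enough to exclude maps satisfying \eqref{eq:qi} for each fixed integer $K$. We fix $K$ and put $\kappa=1/(24K^2)$. In this section the constants $C$ may depend on $d$, $K$ and the parameter $R$ defined next.

\subsection{Regular points}
Let $\rho(y)=d(y,\Pi)$. A point $x\in\HH^d$ is \emph{$R$-regular} if
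\[
\rho(y)\le R+\kappa\,d(x,y)\quad\text{for all }y\in\HH^d .
\]
A point within distance $t$ of an $R$-regular point is $(R+t)$-regular.

\begin{lem}\label{lem:regular}
There is a nonrandom $R_0$ such that a.s.\ the following holds. For every $\xi\in\RR^\nu$ and $u\in\ZZ^\nu$, and all large enough $j$, at least half of the points $(\xi+2^{-i}u,2^{-i})$, $1\le i\le j$, are $R_0$-regular. In particular, every point of $\HH^d$ is $R$-regular for some $R$.
\end{lem}

\begin{proof}
Fix a maximal $1$-separated subset of $\HH^d$. A \emph{hole} is an open ball with center in this set and integer radius $m\ge R-2$ which misses $\Pi$. A given ball of radius $m$ misses $\Pi$ with probability at most $\exp(-ce^{\nu m})$, where $c>0$ depends on $d$ and the intensity.

Let $R\ge3$, and suppose that $x$ is not $R$-regular, as witnessed by $y$. Then there is a hole of radius $m=\lfloor\rho(y)\rfloor-1$ centered within distance $1$ of $y$. Its center is within $m/\kappa$ of $x$.

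Fix points $x_1,\dots,x_j$ with $d(x_i,x_{i'})\ge|i-i'|\log2$. At most $C_0je^{\nu m/\kappa}$ possible centers lie within $m/\kappa$ of one of them, where $C_0=C_0(d)$. So a.s.\ only finitely many holes arise in this way. Choose among them greedily, in order of decreasing radius, a maximal disjoint family. Every $x_i$ which is not $R$-regular is within $3m/\kappa$ of the center of a chosen hole of some radius $m$. Each chosen hole accounts in this way for at most $10m/\kappa$ of the points.

If more than $j/2$ of the points are not $R$-regular, the chosen radii therefore add up to at least $\kappa j/20$. Disjoint balls miss $\Pi$ independently. So for any $t>0$ this event has probability at most
\[
e^{-tj}\exp\Big(C_0j\sum_{m\ge R-2}e^{\nu m/\kappa+20tm/\kappa-ce^{\nu m}}\Big).
\]
Take $t=\nu+2$. For $R$ large, the bound is at most $e^{-(\nu+1)j}$.

Apply this to $x_i=(\zeta+2^{-i}u,2^{-i})$, for each of the $O(2^{\nu j})$ points $\zeta\in2^{-j}\ZZ^\nu$ in a fixed bounded set, and use the Borel--Cantelli lemma. Rounding $\xi$ to such a $\zeta$ moves each $x_i$ by at most $\nu$. So $R_0=R+\nu$ works.
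\end{proof}

\subsection{The boundary map}
Assume that the conclusion of Lemma \ref{lem:regular} holds, and let $f:\Pi\to\Pi'$ satisfy \eqref{eq:qi}. For $x\in\HH^d$, let $Fx\in\Pi'$ be the image under $f$ of a point of $\Pi$ nearest to $x$. Writing $e=K(1+\rho(x)+\rho(y))$, we have
\begin{equation}\label{eq:F}
K^{-1}d(x,y)-e\le d(Fx,Fy)\le Kd(x,y)+e .
\end{equation}
The errors here are unbounded, but the usual theory of boundary maps survives at regular points.

\begin{lem}\label{lem:boundary}
There is a homeomorphism $\varphi$ of $\partial\HH^d$ with the following property. If $x$ is $R$-regular and lies within distance $2$ of the geodesic with endpoints $\xi,\xi^*$, then $Fx$ lies within distance $C$ of the geodesic with endpoints $\varphi(\xi),\varphi(\xi^*)$.
\end{lem}

\begin{proof}
Let $x$ be $R$-regular, $d(x,y)=r$ and $d(y,y')\le1$. By \eqref{eq:F}, for some $C_1\ge1$ depending on $K$ and $R$,
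\begin{equation}\label{eq:steps}
d(Fx,Fy)\ge\frac r{2K}-C,\qquad d(Fy,Fy')\le C_1+\frac r{12K}.
\end{equation}
So the Gromov product of $Fy,Fy'$ at $Fx$ is at least $r/(4K)-C$. For large $r$, the angle between them at $Fx$ is therefore at most $Ce^{-r/(4K)}$.

Sum this bound along unit steps of a geodesic segment $[y,z]$ whose distance $h$ from $x$ is large. The angle between $Fy$ and $Fz$ at $Fx$ is then at most $Ce^{-h/(4K)}$. It follows that $Fy$ converges to a boundary point $\varphi(\xi)$ whenever $y\to\xi\in\partial\HH^d$, and that $\varphi$ is continuous.

Next let $\gamma$ be a unit speed geodesic with $\gamma(0)=x$. Put $p_i=F\gamma(i)$ and $J_i=C_1+|i|/(12K)$, so that $d(p_i,p_{i\pm1})\le J_i$. Let $\sigma$ be the segment $[p_{-T},p_T]$, for a positive integer $T$. We claim that $d(p_0,\sigma)\le C$, uniformly in $T$.

We may assume $d(p_0,\sigma)>3J_0$. Let $i_-<0<i_+$ be the indices nearest to $0$ with $d(p_i,\sigma)\le3J_i$. For $i_-<i<i_+$, the segments $[p_i,p_{i\pm1}]$ stay at distance at least $2J_i$ from $\sigma$. Their nearest point projections to $\sigma$ thus have length at most $J_i/\cosh(2J_i)\le e^{-J_i}$, and these lengths add up to at most $C$. Comparing with \eqref{eq:F}, we obtain
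\[
\frac{i_+-i_-}{2K}-C\le d(p_{i_-},p_{i_+})\le3J_{i_-}+3J_{i_+}+C\le\frac{i_+-i_-}{4K}+C .
\]
Hence $i_+\le C$, and the claim follows.

Letting $T\to\infty$, we see that the endpoints of $\gamma$ have distinct images, and that the geodesic joining the images passes within $C$ of $Fx$. Every geodesic contains a regular point, so $\varphi$ is injective. A continuous injection of a sphere into itself is a homeomorphism. Finally, moving $x$ by at most $2$ increases $R$ by at most $2$ and moves $Fx$ by at most $C$.
\end{proof}

We shall use the standard fact that the points within distance $C$ of all three sides of an ideal triangle form a set whose diameter is bounded in terms of $C$.

\begin{prop}\label{prop:nowhere}
A.s., for every $f:\Pi\to\Pi'$ satisfying \eqref{eq:qi}, there is no $\xi\in\RR^\nu$ with $\varphi(\xi)\ne\infty$ at which $\varphi$ has an invertible derivative.
\end{prop}

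\begin{proof}
We first describe an event of full probability. Fix integers $H,L,j\ge1$, a rational matrix $B$ with $\|B^{-1}\|\le H$, and points $\zeta,\zeta'\in2^{-j}\ZZ^\nu$ of norm at most $H$. Let $S$ be the set of pairs $(i,u)$, with $j/4<i\le j$ and $u\in\{1,\dots,L\}^\nu$, for which $(\zeta+2^{-i}u,2^{-i})$ is $(R_0+\nu)$-regular. Let $E$ be the event that $|S|\ge L^\nu j/4$ and that, for every $(i,u)\in S$, the ball of radius $H$ about $(\zeta'+2^{-i}Bu,2^{-i})$ meets $\Pi'$.

Each of these balls meets a number of the others which is bounded in terms of $H$ and $d$. Given $\Pi$, we may therefore choose a fixed proportion of them to be disjoint. These meet $\Pi'$ independently, each with the same probability, which is less than $1$. Hence
\[
\PP(E)\le\exp(-c_HL^\nu j),
\]
where $c_H>0$ does not depend on $L$, $j$ or $B$. There are $O_H(2^{2\nu j})$ pairs $(\zeta,\zeta')$. Choose $L=L(H)$ with $c_HL^\nu>2\nu$. By the Borel--Cantelli lemma, a.s.\ for every $H$ and $B$ there are only finitely many $j$ for which one of the events $E$ occurs.

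Now suppose that $\varphi(\xi)=\xi'\in\RR^\nu$ and that $\varphi$ has an invertible derivative $A$ at $\xi$. Let $e_1$ be the first basis vector. The point $x=(\xi+ru,r)$ is within distance $2$ of each side of the ideal triangle with vertices $\xi+ru$ and $\xi+r(u\pm e_1)$. Apply to the image of this triangle the isometry $(z,t)\mapsto((z-\xi')/r-Au,\ t/r)$. For fixed $u$, as $r\to0$, the result converges to the triangle with vertices $0,\pm Ae_1$. By Lemma \ref{lem:boundary}, there is a constant $R_1$, \emph{independent of $u$}, with the following property. For each $u$ and all small enough $r$,
\begin{equation}\label{eq:zoom}
(\xi+ru,r)\text{ is $(R_0+2\nu)$-regular}\ \Longrightarrow\ d\big((\xi'+rAu,r),\Pi'\big)\le R_1 .
\end{equation}

Choose an integer $H>\max\{R_1,\|\xi\|,\|\xi'\|,\|A^{-1}\|\}+\nu+1$, and let $L=L(H)$. Choose a rational matrix $B$ with $\|B^{-1}\|\le H$ and $\|(A-B)u\|\le1$ for all $u\in\{1,\dots,L\}^\nu$. For each $j$, round $\xi,\xi'$ to points $\zeta,\zeta'$ of $2^{-j}\ZZ^\nu$. For large $j$, Lemma \ref{lem:regular} gives $|S|\ge L^\nu j/4$. For $(i,u)\in S$, the point $(\xi+2^{-i}u,2^{-i})$ is $(R_0+2\nu)$-regular, so \eqref{eq:zoom} shows that the corresponding ball meets $\Pi'$. Thus $E$ occurs for every large $j$, a contradiction.
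\end{proof}

\subsection{Final step}
We need the following theorem. Its first assertion is due to Heinonen and Koskela \cite{HK}, and the second is classical \cite[\S\S32--33]{Vaisala}.

\begin{thm}\label{thm:HK}
Let $\psi$ be a homeomorphism of $\RR^\nu$, $\nu\ge2$. Suppose that there is $C$ such that for every $\xi\in\RR^\nu$,
\[
\liminf_{r\to0}\ \frac{\max_{\|z-\xi\|=r}\|\psi(z)-\psi(\xi)\|}{\min_{\|z-\xi\|=r}\|\psi(z)-\psi(\xi)\|}\le C .
\]
Then $\psi$ is quasiconformal. Consequently, it has an invertible derivative almost everywhere.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $d\ge3$, and work on the event of full probability on which Lemma \ref{lem:regular} and Proposition \ref{prop:nowhere} hold. Suppose that $f:\Pi\to\Pi'$ satisfies \eqref{eq:qi}. Choose an isometry $g$ of $\HH^d$ with $g(\varphi(\infty))=\infty$, so that $\psi=g\circ\varphi$ is a homeomorphism of $\RR^\nu$.

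Fix $\xi\in\RR^\nu$. By Lemma \ref{lem:regular} with $u=0$, there are arbitrarily small $r$ for which $x=(\xi,r)$ is $R_0$-regular. For such an $r$, let $\|z-\xi\|=r$. Then $x$ is within distance $2$ of each side of the ideal triangle $(\xi,z,\infty)$. By Lemma \ref{lem:boundary}, $g(Fx)$ is within distance $C$ of each side of the triangle $(\psi(\xi),\psi(z),\infty)$. So $\|\psi(z)-\psi(\xi)\|$ is comparable to the height of $g(Fx)$, with constants depending only on $d$, $K$ and $R_0$.

This height does not depend on $z$. Hence Theorem \ref{thm:HK} applies, and $\varphi$ has an invertible derivative at almost every point. This contradicts Proposition \ref{prop:nowhere}.
\end{proof}

\begin{rem}
The assumption $d\ge3$ was used only to apply Theorem \ref{thm:HK}. In the plane, Proposition \ref{prop:nowhere} shows that the boundary map of any quasi-isometry from $\Pi$ to $\Pi'$ has no point with a finite nonzero derivative.
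\end{rem}

\end{document}
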